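\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Cyclotomic Lattices Reach the Shannon Limits:\\
A Maxwell Construction for Covering, Quantization, and Coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The integers of a cyclotomic field can be as efficient as a random lattice.
We prove that $\Z[\zeta_m]$ has covering density $e^{o(n)}$, and normalized
second moment tending to $1/(2\pi e)$, exactly when
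$\sum_{p\mid m}\log p/(p-1)$ diverges. If $m$ is the product of the first
primes, the codifferent achieves the capacity of the unconstrained Gaussian
channel with vanishing block error probability, and one explicit principal
ideal is good for all three tasks. The proofs rest on a Maxwell construction
for the EXIT curve of a tensor product of lattices.
\end{abstract}

\begin{IEEEkeywords}
cyclotomic field, ideal lattice, covering, quantization, Poltyrev capacity,
Area Theorem, EXIT curve, Maxwell construction
\end{IEEEkeywords}

\section{Introduction}
\IEEEPARstart{R}{andom} lattices of high dimension are asymptotically optimal
for covering space \cite{Rog59}, for quantization \cite{ZF96}, and for
communication in Gaussian noise \cite{Pol94}. One ensemble serves all three
purposes \cite{ELZ05}. The lattices supplied by number theory have so far done
less well. The ring $\Z[\zeta_p]$, $p$ prime, has covering density
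$(\pi e/6+o(1))^{n/2}$ \cite{Len75}, and the rings of integers in class field
towers have been shown to come within a constant gap of capacity \cite{VL15}.
This leaves the question whether a ring of integers, or an ideal that one can
write down, reaches the limits themselves. Cyclotomic fields look like poor
candidates, since their discriminants are large and their rings of integers
have very short vectors.

We show that they nevertheless answer the question in the affirmative. The
tool is the Maxwell construction of M\'easson, Montanari, and Urbanke
\cite{MMU08}. For sparse graph codes on the erasure channel, they obtain the
EXIT curve of the optimal decoder by cutting the curve of a local decoder with
a vertical line. The Area Theorem \cite{AKB04} places the cut where the
guesses of the decoder are balanced by confirmations. We find the same picture
when roots of unity are adjoined to a lattice. Each large prime $p$ cuts an
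area of about $\log p/(p-1)$ off the EXIT curve. If these areas have a
divergent sum, only a step is left, and the Area Theorem puts the step at the
Shannon limit.

Structured lattices that reach these limits are known from other sources.
Polar lattices are good for coding \cite{LYLW19} and for quantization
\cite{LLLB24}, and an averaging device going back to Davenport \cite{Dav52}
turns good quantizers into good coverings. Those lattices are designed for the
purpose, by ranking synthetic channels. Ours involve no design. In this
respect the closest precedents are the proofs that Reed--Muller codes achieve
capacity \cite{KKMPSU17,RP24,AS23}. The idea of combining an Area Theorem
with symmetry and nesting comes from that line of work.

\subsection{Preliminaries}
Let $\Lambda\subset\R^n$ be a lattice of covolume $V$. Logarithms are natural,
and a Gaussian vector ``of variance $t$'' has law $N(0,tI)$. Let $R(\Lambda)$
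be the covering radius. Let $\sigma^2(\Lambda)=\E|U|^2/n$, where $U$ is uniform
on the Voronoi cell. Let $P_e(\Lambda,t)$ be the probability that a Gaussian
vector of variance $t$ falls outside this cell. The reference scale is
\[
t_\Lambda=\frac{V^{2/n}}{2\pi e}.
\]
Since the Gaussian maximizes entropy for a given second moment,
$t_\Lambda\le\sigma^2\le R^2/n$.

\begin{definition}[Good Lattices]
A sequence of lattices with $n\to\infty$ is good for \emph{covering} if
$R^2/(nt_\Lambda)\to1$, for \emph{quantization} if $\sigma^2/t_\Lambda\to1$,
and for \emph{coding} if $P_e(\Lambda,\theta t_\Lambda)\to0$ for every
$\theta<1$.
\end{definition}
These conditions say, in turn, that the covering density is $e^{o(n)}$, that
the normalized second moment tends to $1/(2\pi e)$, and that the Poltyrev
capacity is achieved.

Let $\zeta_m$ be a primitive $m$th root of unity, and give $\Z[\zeta_m]$ the
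inner product $\operatorname{Tr}(\alpha\bar\beta)/m$. The dimension is
$n=\varphi(m)$. For a squarefree divisor $d$ of $m$, define
\[
\Lambda_{m,d}=\Bigl(\prod_{p\mid d}(1-\zeta_p)\Bigr)\Z[\zeta_m].
\]
The choice $d=1$ gives the ring. If $d$ is the radical of $m$, we get $m$ times
the codifferent.

We recall the standard description of these lattices; see, e.g.,
\cite{LPR13,DvW18}. The root lattice $A_{p-1}$ is the intersection of $\Z^p$
with the hyperplane of vectors whose coordinates sum to zero. Its dual
$A_{p-1}^*$ is the orthogonal projection of $\Z^p$ onto that hyperplane. In
$\Z[\zeta_p]$ we have $\langle\zeta_p^i,\zeta_p^j\rangle=\delta_{ij}-1/p$.
Hence the ring is $A^*_{p-1}$ and the ideal $(1-\zeta_p)$ is $A_{p-1}$. Rings
and trace forms of coprime conductors multiply, so for squarefree $m$
\begin{equation}\label{eq:tensor}
\Lambda_{m,d}=\bigotimes_{p\mid d}A_{p-1}\ \otimes\bigotimes_{p\mid m/d}A^*_{p-1}.
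\end{equation}
For general $m$ the lattice is an orthogonal sum of copies of the one
belonging to the radical. Taking copies changes neither $R^2/(nt_\Lambda)$ nor
$\sigma^2/t_\Lambda$. We therefore assume in all proofs that $m$ is squarefree.

Finally, set
\[
\ell(p)=\frac{\log p}{p-1},\qquad \kappa(m)=\sum_{p\mid m}\ell(p).
\]
The covolume of $A_{p-1}$ is $\sqrt p$, and so
\begin{equation}\label{eq:scale}
t_{\Lambda\otimes A_{p-1}}=e^{\ell(p)}t_\Lambda,\qquad
t_{\Lambda\otimes A^*_{p-1}}=e^{-\ell(p)}t_\Lambda .
\end{equation}
By the prime number theorem, $\sum_{p\le x}\ell(p)-\log x$ converges as
$x\to\infty$.

\subsection{Overview of Results}
For covering and quantization we obtain a complete criterion.

\begin{theorem}[Covering and Quantization]\label{th:cover}
Let $m$ run through any sequence tending to infinity. The following are
equivalent.
\begin{enumerate}
\item[(a)] $\kappa(m)\to\infty$.
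\item[(b)] $\Z[\zeta_m]$ is good for covering.
\item[(c)] $\Z[\zeta_m]$ is good for quantization.
\item[(d)] The codifferent of $\Z[\zeta_m]$ is good for quantization.
\end{enumerate}
In this case, the ratios defining (b), (c), and (d) are
$1+O(\kappa(m)^{-1/5})$.
\end{theorem}

For coding we pass from the ring to an ideal. Example~\ref{ex:ring} explains
why.

\begin{theorem}[Coding]\label{th:code}
Let $m$ be the product of the primes up to $x$, and let $p_{\max}$ be the
largest of them. Let $\Lambda=\Lambda_{m,d}$ with $d=m$ or $d=m/p_{\max}$.
For every $\theta<1$ and all large $x$,
\[
P_e(\Lambda,\theta t_\Lambda)\le\exp(-x^{3/2}/3).
\]
Both sequences are good for coding and for quantization. The one with
$d=m/p_{\max}$ is also good for covering.
\end{theorem}
Since $n\le4^x$, the error probability decays faster than any power of the
dimension.

\subsection{Paper Outline}
Section~\ref{sec:area} states the Area Theorem for lattices and shows how
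symmetry constrains the EXIT curve. Section~\ref{sec:step} contains the two
central estimates, which measure the effect of one tensor factor. We add them
up in Section~\ref{sec:maxwell} to obtain the Maxwell construction.
Theorems~\ref{th:cover} and \ref{th:code} follow in Sections~\ref{sec:cover}
and \ref{sec:block}. We close with further examples and open questions. Two
proofs are placed in the appendices.

\section{Lattices of Fixed Dimension: Area Theorem and Isotropy}\label{sec:area}
Let $Z_t$ be Gaussian of variance $t$, and let $Y_t=Z_t\bmod\Lambda$. This is
what a lattice decoder knows about the noise. Given $Y_t$, the vector $Z_t$ is
discrete. Define
\[
H_\Lambda(t)=\frac1nH(Z_t\mid Y_t),\qquad
D_\Lambda(t)=\frac1n\,\mathrm{KL}(Y_t\,\|\,\text{uniform on }\R^n/\Lambda).
\]
The second quantity is the capacity per dimension of the mod-$\Lambda$ channel
\cite{FTC00}. The \emph{EXIT function} and its complement are
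\[
h_\Lambda(t)=\frac{\E|Z_t-f_t(Z_t)|^2}{nt},\qquad
q_\Lambda(t)=1-h_\Lambda(t)=\frac{\E|f_t(Z_t)|^2}{nt},
\]
where $f_t$ is the $\Lambda$-periodic function with
$f_t(Z_t)=\E[Z_t\mid Y_t]$. Both lie in $(0,1)$. We omit the subscript
$\Lambda$ when it is clear.

By Bayes' rule,
\begin{equation}\label{eq:L}
nH(t)=\E L_t(Z_t),\qquad
L_t(z)=\log\sum_{v\in\Lambda}\exp\frac{2\langle z,v\rangle-|v|^2}{2t}.
\end{equation}
The function $L_t$ is nonnegative and convex, and
$t\nabla L_t(z)=z-f_t(z)$. It is at least $\log2$ outside the Voronoi cell.
Using this, and then $\log(1+\sum y_v)\le\sum\sqrt{y_v}$, we get
\begin{equation}\label{eq:union}
P_e(\Lambda,t)\log2\le nH(t)\le\sum_{v\ne0}e^{-|v|^2/(8t)}.
\end{equation}

The Area Theorem takes the following form. It is a restatement of de Bruijn's
identity; compare \cite{GSV05,MMRU09}.

\begin{theorem}[Area Theorem]\label{th:area}
For every lattice and every $t>0$,
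\[
H(t)=\frac12\int_0^th(u)\frac{\de u}{u},\qquad
D(t)=\frac12\int_t^\infty q(u)\frac{\de u}{u},\qquad
H(t)-D(t)=\frac12\log\frac{t}{t_\Lambda}.
\]
\end{theorem}
\begin{proof}
The density $\mu_t$ of $Y_t$ is the Gaussian density multiplied by $e^{L_t}$.
Taking the expectation of $\log(V\mu_t(Z_t))$ gives the third identity.
Further, $\mu_t$ solves the heat equation and $\nabla\log\mu_t=-f_t/t$.
Integration by parts on the torus gives
$n\,\de D/\de t=-\frac12\E|\nabla\log\mu_t|^2=-nq(t)/(2t)$.
Finally, $\mu_t\to1/V$ uniformly as $t\to\infty$, and $H(t)\to0$ as $t\to0$
by \eqref{eq:union}.
\end{proof}

In particular, $H$ increases and $D$ decreases, and both are
$\frac12$-Lipschitz in $\log t$. At $t=t_\Lambda$ the area under the EXIT curve
to the left balances the area above it to the right. We call
\[
\gamma(\Lambda)=H(t_\Lambda)=D(t_\Lambda)
\]
the \emph{gap} of $\Lambda$. It measures how far the curve is from a step.

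\begin{definition}[Isotropy]
A lattice is \emph{isotropic} if the only matrices that commute with all its
orthogonal automorphisms are the scalar ones.
\end{definition}
The lattices $\Z$, $A_{p-1}$, and $A_{p-1}^*$ are isotropic, because the
standard representation of the symmetric group is absolutely irreducible.
Tensor products of isotropic lattices are isotropic. This covers all the
lattices in \eqref{eq:tensor}.

We use two elementary properties of Gaussian vectors.

\begin{fact}[Smoothing]\label{fact:smooth}
Let $Z=Z'+Z''$, where $Z'$ and $Z''$ are independent Gaussians of variances
$\rho t$ and $(1-\rho)t$. Let $r$ be an odd, square-integrable vector field
with $\E[r(Z)Z^T]=0$. Then $\E[r(Z)\mid Z']$ is uncorrelated with $Z'$, and
its mean square is at most $\rho^3\E|r(Z)|^2$.
\end{fact}
Indeed, $r$ has only Hermite components of degree $j\ge3$. Conditioning
preserves the degree and multiplies the mean square by $\rho^j$.

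\begin{fact}[Second Look]\label{fact:look}
Let $W$ be Gaussian of variance $w$, independent of $Z_t$, and let
$1/t'=1/t+1/w$. Given $(Y_t,Z_t+W)$, the entropy of $Z_t$ is $nH(t')$ and its
minimum mean square error is $nt'h(t')$.
\end{fact}
Indeed, given $Z_t+W$, the vector $Z_t$ is Gaussian of variance $t'$ about a
known center.

For an isotropic lattice $\E[f_t(Z_t)Z_t^T]$ is scalar. Writing $q=q(t)$, we
therefore have
\begin{equation}\label{eq:split}
f_t(z)=qz+r(z),\qquad \E|r(Z_t)|^2=q(1-q)nt,
\end{equation}
with $r$ as in Fact~\ref{fact:smooth}. This yields bounds that do not depend
on the dimension.

\begin{lemma}[EXIT Curves of Isotropic Lattices]\label{lem:iso}
Let $\Lambda$ be isotropic.
\begin{enumerate}
\item[(i)] For $0<\rho\le1$, $h(\rho t)/q(\rho t)\le\rho^2h(t)/q(t)$. In
particular, $h$ is increasing.
\item[(ii)] $q(t)\le e^{-4H(t)}\le(t_\Lambda/t)^2$, and
$D(t)\le\frac14(t_\Lambda/t)^2$.
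\item[(iii)] If $D(t)\ge\eta$ with $\eta\in(0,1]$, then $q\ge\eta^2/8$ on
$(0,te^\eta]$.
\item[(iv)] $H(t)\le13(t/t_\Lambda)^2$ for $t\le t_\Lambda/e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $s=\rho t$ and $q=q(t)$. The field $g(z)=\E f_t(z+Z_{t-s})$ is
periodic. By \eqref{eq:split} and Fact~\ref{fact:smooth},
\[
\E\langle g(Z_s),f_s(Z_s)\rangle=\E\langle g(Z_s),Z_s\rangle=qns,\qquad
\E|g(Z_s)|^2\le q^2ns+\rho^3q(1-q)nt.
\]
The Cauchy--Schwarz inequality gives $q(s)\ge q/(q+(1-q)\rho^2)$, which is (i).

(ii) By (i) and the Area Theorem,
\[
\frac12\log\frac t{t_\Lambda}\le H(t)\le
\frac12\int_0^1\frac{(1-q)\rho\,\de\rho}{q+(1-q)\rho^2}=\frac14\log\frac1q.
\]
Integrating the resulting bound on $q$ gives the bound on $D$.

(iii) Choose $t'$ with $D(t')=\eta/2$. Then $t'\ge te^\eta$, and
$t_\Lambda/t'\le e^{2D(t')}\le e$. For $u\ge t'$, parts (i) and (ii) give
$q(u)\le\sqrt{q(t')}\,t_\Lambda/u$. Integrating, we find
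$\eta\le e\sqrt{q(t')}$. Now use that $q$ is decreasing.

(iv) We have $D(t_\Lambda/e^2)\ge1$, so $q(t_\Lambda/e)\ge1/8$ by (iii). By
(ii) and (i), $4H(t)\le h(t)/q(t)\le7(et/t_\Lambda)^2$.
\end{proof}

\section{Adjoining One Root of Unity}\label{sec:step}
In this section $\Lambda$ is isotropic and $p\ge2$ is any integer. Let
$Z_1,\dots,Z_p$ be independent Gaussians of variance $t$. Write
$Y_i=Z_i\bmod\Lambda$ and $Y=(Y_1,\dots,Y_p)$. For $\eta\in(0,1]$ set
\[
b(\eta)=3\log(1/\eta)+6.
\]

\subsection{The Ideal}
The lattice $\Lambda\otimes A_{p-1}$ consists of the $p$-tuples of vectors of
$\Lambda$ with sum zero. In the language of \cite{MMU08}, decoding the $p$
blocks separately requires $npH_\Lambda(t)$ nats of guesses, and the zero-sum
condition supplies the confirmations. The next lemma says that it supplies
almost as many as the change of covolume permits, as long as something remains
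to be guessed.

\begin{lemma}[Confirmations]\label{lem:ideal}
Let $\Lambda'=\Lambda\otimes A_{p-1}$. Then
$0\le H_\Lambda(t)-H_{\Lambda'}(t)\le\ell(p)/2$. If $H_\Lambda(t)\ge\eta$, then
\[
H_\Lambda(t)-H_{\Lambda'}(t)\ge\frac{\log p-b(\eta)}{2(p-1)}.
\]
\end{lemma}
\begin{proof}
Let $S=Z_1+\dots+Z_p$. The pair $(Y,S)$ determines $(Z_1,\dots,Z_p)$ exactly up
to $\Lambda'$. By \eqref{eq:L} and the chain rule,
\begin{equation}\label{eq:chain}
n(p-1)H_{\Lambda'}(t)=H(Z_1,\dots,Z_p\mid Y,S)=npH_\Lambda(t)-H(S\mid Y).
\end{equation}
Conditioning on $Z_2,\dots,Z_p$ gives $H(S\mid Y)\ge nH_\Lambda(t)$. Keeping
only $S\bmod\Lambda$ gives
$H(S\mid Y)\le nH_\Lambda(pt)\le nH_\Lambda(t)+\frac n2\log p$.
This proves the first claim.

For the second we may assume $p\eta^3\ge1$. Let $W$ be an independent Gaussian
of variance $u$, and define
\[
g=\E[W\mid Y,S+W],\qquad a=a(u)=\frac{\E|g|^2}{nu}.
\]
We show that $a(u)$ is small over a long range of $u$. The reason is that $g$
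could otherwise be converted into an impossibly good estimator for one block.

By isotropy, $g=aW+r$, where $\E[rW^T]=0$ and $\E|r|^2\le anu$. Moreover, $r$
is an odd function of $(Z_1,\dots,Z_p,W)$ and is symmetric in the $Z_i$. Put
\[
r_0=\E[r\mid W],\qquad r_i=\E[r\mid W,Z_i]-r_0\quad(1\le i\le p).
\]
These are mutually orthogonal components of the Hoeffding decomposition of
$r$. Hence $\E|r_0|^2\le anu$ and $\E|r_1|^2\le anu/p$.

Let $w=t/\eta$ and suppose $u\ge w$. Split $W=W'+W''$ into independent
Gaussians, with $W'$ of variance $w$. Consider
\[
\tilde g=\E[g\mid Z_1,W']=aW'+\E[r_0\mid W']+\E[r_1\mid Z_1,W'].
\]
The last two terms are orthogonal, and Fact~\ref{fact:smooth} applies to
$r_0$. Therefore
\[
\E|\tilde g-aW'|^2\le anu\bigl((w/u)^3+1/p\bigr).
\]
On the other hand, $\tilde g$ is obtained from $g$ by integrating out
$Z_2,\dots,Z_p,W''$. It is thus a function of $(Y_1,Z_1+W')$. Given this pair,
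estimating $W'$ is the same as estimating $Z_1$. By Fact~\ref{fact:look}, the
left side of the last display is at least $a^2nt'h(t')$, where
$t'=t/(1+\eta)$.

We have $H_\Lambda(t')\ge\eta/2$. Lemma~\ref{lem:iso}(ii) gives
$h(t')\ge1-e^{-2\eta}\ge2\eta/3$, so $t'h(t')\ge\eta t/3$. We conclude that
\begin{equation}\label{eq:a}
a(u)\le\frac{3t^2}{\eta^4u^2}+\frac{3u}{p\eta t}\qquad(u\ge t/\eta).
\end{equation}

Take $u_1=t/\eta^2$ and $u_2=p\eta t\ge u_1$. The I-MMSE identity \cite{GSV05}
says that $-\frac{\de}{\de u}I(S;S+W\mid Y)$ is the minimum mean square error
of $S$ given $(Y,S+W)$, divided by $2u^2$. This error equals $(1-a(u))nu$.
For $W$ of variance $u_1$, \eqref{eq:a} therefore yields
\[
I(S;S+W\mid Y)\ge\frac n2\int_{u_1}^{u_2}(1-a(u))\frac{\de u}u
\ge\frac n2\Bigl(\log(p\eta^3)-\frac92\Bigr).
\]
Conditioning on $Z_2,\dots,Z_p$ and using Fact~\ref{fact:look}, we also have
\[
H(S\mid Y,S+W)\ge nH_\Lambda\bigl(t/(1+\eta^2)\bigr)\ge nH_\Lambda(t)-n/2.
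\]
The two left sides add up to $H(S\mid Y)$. Substitute the sum into
\eqref{eq:chain}.
\end{proof}

\subsection{The Ring}
The statement for $A_{p-1}^*$ is the mirror image of Lemma~\ref{lem:ideal},
but it needs a different proof.

\begin{lemma}[Smoothing by a Common Shift]\label{lem:ring}
Let $\Lambda'=\Lambda\otimes A^*_{p-1}$. Then
$0\le D_\Lambda(t)-D_{\Lambda'}(t)\le\ell(p)/2$. If $D_\Lambda(t)\ge\eta$, then
\[
D_\Lambda(t)-D_{\Lambda'}(t)\ge\frac{\log p-b(\eta)}{2(p-1)}.
\]
\end{lemma}
\begin{proof}
Let $\mathbb T=\R^n/\Lambda$. The lattice $\Lambda'$ is the projection of
$\Lambda^p$ along the diagonal, so its torus is $\mathbb T^p$ modulo the
diagonal copy of $\mathbb T$. Let $W_s$ be an independent Gaussian of variance
$s$. Let $k(s)$ be the divergence of $(Y_i+W_s)_{i\le p}$ from the uniform law
on $\mathbb T^p$. Then
\[
k(0)=npD_\Lambda(t),\qquad k(\infty)=n(p-1)D_{\Lambda'}(t).
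\]
For $\Theta$ uniform on $\mathbb T$, the difference $k(0)-k(\infty)$ equals
$I(\Theta;(Y_i+\Theta)_{i\le p})$. The mean $\bar Z$ of the $Z_i$ is
independent of the differences $Z_i-\bar Z$. By data processing, this mutual
information is at most
\[
I(\Theta;\Theta+\bar Z)=nD_\Lambda(t/p)\le nD_\Lambda(t)+\tfrac n2\log p .
\]
This gives the upper bound.

For the lower bounds, let $\mu$ be the density of $(Y_i+W_s)_{i\le p}$. It
solves the heat equation in the diagonal directions. Hence
\[
-2k'(s)=\E\Bigl|\sum_i\nabla_i\log\mu\Bigr|^2
\ge\frac{(\E\sum_i\operatorname{div}_iG)^2}{\E|G|^2}
\]
for every smooth nonzero $G:\mathbb T^p\to\R^n$, by integration by parts and
Cauchy--Schwarz. Take $G(y)=\sum_if_{t+s}(y_i)$. Write
\[
\rho=\frac s{t+s},\qquad q=q_\Lambda(t+s),\qquad
\beta=\rho\bigl(q+(1-q)\rho^2\bigr)\le\rho .
\]
Gaussian integration by parts gives $\E\sum_i\operatorname{div}_iG=npq$. The
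summands of $G$ are independent given $W_s$. By \eqref{eq:split} and
Fact~\ref{fact:smooth},
\[
\E|G|^2\le npq(t+s)\bigl(1+(p-1)\beta\bigr).
\]
Since $\de s/(t+s)=\de\rho/(1-\rho)$, integration yields
\[
pD_\Lambda(t)-(p-1)D_{\Lambda'}(t)\ge
\frac12\int_0^1\frac{pq}{1+(p-1)\beta}\,\frac{\de\rho}{1-\rho}.
\]
The Area Theorem reads $D_\Lambda(t)=\frac12\int_0^1q\,\de\rho/(1-\rho)$.
Subtract it, divide by $p-1$, and use $1-\beta\ge1-\rho$. The result is
\begin{equation}\label{eq:ring}
D_\Lambda(t)-D_{\Lambda'}(t)\ge\frac12\int_0^1\frac{q\,\de\rho}{1+(p-1)\beta}\ge0 .
\end{equation}

Now assume $D_\Lambda(t)\ge\eta$, and put $K=8/\eta^2$. For
$\rho\le K^{-1/2}$ we have $t+s\le te^\eta$, so $q\ge1/K$ by
Lemma~\ref{lem:iso}(iii). On this range the integrand in \eqref{eq:ring} is at
least
\[
\frac1{K+(p-1)\rho(1+K\rho^2)}\ge\frac1{K+(p-1)\rho}-\frac{K\rho}{p-1}.
\]
The integral of the right side over $[0,K^{-1/2}]$ is
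\[
\frac{\log(1+(p-1)K^{-3/2})-\frac12}{p-1}
\ge\frac{\log p-\frac32\log K-\frac12}{p-1}
\ge\frac{\log p-b(\eta)}{p-1}.\qedhere
\]
\end{proof}

\section{Maxwell Construction}\label{sec:maxwell}
The errors in Lemmas~\ref{lem:ideal} and \ref{lem:ring} do not depend on the
lattice or on its dimension. We can therefore iterate.

\begin{theorem}[Maxwell Construction]\label{th:maxwell}
Let $\Lambda$ be isotropic, let $p_1,\dots,p_k\ge P\ge2$, and put
$\Delta=\sum_i\ell(p_i)$. Define
\[
\Lambda^+=\Lambda\otimes\bigotimes_iA_{p_i-1},\qquad
\Lambda^-=\Lambda\otimes\bigotimes_iA^*_{p_i-1}.
\]
Then, for all $t>0$ and $\eta\in(0,1]$,
\begin{align*}
\max\Bigl\{0,H_\Lambda(t)-\frac\Delta2\Bigr\}\le H_{\Lambda^+}(t)
&\le\max\Bigl\{\eta,H_\Lambda(t)-\frac\Delta2+\frac{b(\eta)\Delta}{2\log P}\Bigr\},\\
\max\Bigl\{0,D_\Lambda(t)-\frac\Delta2\Bigr\}\le D_{\Lambda^-}(t)
&\le\max\Bigl\{\eta,D_\Lambda(t)-\frac\Delta2+\frac{b(\eta)\Delta}{2\log P}\Bigr\}.
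\end{align*}
\end{theorem}
\begin{proof}
Add the factors one by one. By Lemma~\ref{lem:ideal}, the $i$th factor lowers
$H(t)$ by an amount between $0$ and $\ell(p_i)/2$. This gives the lower bound.
If the final value is at least $\eta$, then so are all the earlier ones. The
$i$th decrease is then at least $\frac12\ell(p_i)(1-b(\eta)/\log P)$, which
gives the upper bound. The second line follows in the same way from
Lemma~\ref{lem:ring}.
\end{proof}

\begin{example}[Cutting the Curve of the Integers]\label{ex:cut}
Fix $\Delta>0$. Let $m$ be the product of the primes in $(x,e^\Delta x]$, so
that $\kappa(m)\to\Delta$ as $x\to\infty$. Apply Theorem~\ref{th:maxwell} with
$\Lambda=\Z$ and $\eta=1/\log x$. By Lemma~\ref{lem:iso}(i), $H$ and $D$ are
convex in $\log t$. Their derivatives therefore converge wherever the limits
are differentiable.

For the codifferent, the EXIT function tends to $0$ for $t<t_+$ and to
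$h_\Z(t)$ for $t>t_+$. For the ring, it tends to $h_\Z(t)$ for $t<t_-$ and to
$1$ for $t>t_-$. The jumps are located by
\[
\int_0^{t_+}h_\Z(t)\frac{\de t}t=\Delta=\int_{t_-}^\infty(1-h_\Z(t))\frac{\de t}t .
\]
The curve $h_\Z$ belongs to a decoder that treats each integer coordinate on
its own. It plays the part that the belief propagation curve plays in
\cite{MMU08}.
\end{example}

When $\Delta$ is large, almost nothing remains of the initial curve.

\begin{corollary}[Gap of Cyclotomic Lattices]\label{cor:gap}
Let $m$ be squarefree and $\kappa=\kappa(m)$. Then
\[
\gamma(\Lambda_{m,1})\ge H_\Z\Bigl(\frac{e^{-\kappa}}{2\pi e}\Bigr),\qquad
\gamma(\Lambda_{m,m})\ge D_\Z\Bigl(\frac{e^{\kappa}}{2\pi e}\Bigr).
\]
As $\kappa\to\infty$, both gaps are $O((\log\kappa)^2/\kappa)$.
\end{corollary}
\begin{proof}
By \eqref{eq:scale} and the Area Theorem, in the setting of
Theorem~\ref{th:maxwell},
\begin{equation}\label{eq:tails}
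H_\Lambda(t_{\Lambda^+})-\frac\Delta2=D_\Lambda(e^\Delta t_\Lambda),\qquad
D_\Lambda(t_{\Lambda^-})-\frac\Delta2=H_\Lambda(e^{-\Delta}t_\Lambda).
\end{equation}
The lower bounds follow on taking $\Lambda=\Z$.

For the upper bounds, select prime factors of $m$ in decreasing order until
their weight $\Delta$ reaches $\log\kappa$. Then $\Delta\le\log\kappa+1$. Let
$P$ be the last prime selected. The remaining primes have weight
$\kappa-\Delta\le\log P+O(1)$, so $\log P\ge\kappa/2$ for large $\kappa$. Let
$\Lambda$ be the tensor product of the factors belonging to the remaining
primes. By Lemma~\ref{lem:iso}(ii) and (iv), both expressions in
\eqref{eq:tails} are at most $13\kappa^{-2}$. Apply Theorem~\ref{th:maxwell}
with $\eta=1/\kappa$.
\end{proof}

\section{Covering and Quantization}\label{sec:cover}
We now translate the gap into geometry.

\begin{lemma}[Gap and Second Moment]\label{lem:moment}
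Let $\Lambda$ be isotropic, and put $\xi=\frac12\log(\sigma^2/t_\Lambda)$. Then
\[
\xi\le2\gamma(\Lambda)^{1/4},\qquad \gamma(\Lambda)\le\xi+\sqrt{2\xi}.
\]
\end{lemma}
Appendix~\ref{app:moment} gives the proof. The passage from the second moment
to the covering radius is the averaging device mentioned in the introduction;
compare \cite{Dav52,Len75}.

\begin{lemma}[Averaging]\label{lem:average}
For any lattice $\Lambda$, let $\Lambda'=\Lambda\otimes A_{p-1}^*$ and
$n'=n(p-1)$. Then
\[
\frac{R(\Lambda')^2}{n't_{\Lambda'}}\le
\frac p{p-1}\,e^{\ell(p)}\,\frac{\sigma^2(\Lambda)}{t_\Lambda}.
\]
\end{lemma}
\begin{proof}
If $z=(z_1,\dots,z_p)$ has sum zero, then
$\dist(z,\Lambda')^2=\min_{y\in\R^n}\sum_i\dist(z_i+y,\Lambda)^2$.
The minimum is at most the average over $y\in\R^n/\Lambda$, which is
$pn\sigma^2(\Lambda)$. Now use \eqref{eq:scale}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cover}]
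Assume (a). Corollary~\ref{cor:gap} and Lemma~\ref{lem:moment} give (c) and
(d), with the stated rate. The largest prime factor $p$ of $m$ satisfies
$\log p\ge\kappa(m)-O(1)$, and $\kappa(m/p)\ge\kappa(m)-1$. Applying
Lemma~\ref{lem:average} to $\Z[\zeta_{m/p}]$ gives (b), with the same rate.

If (a) fails, then $\kappa(m)$ is bounded along a subsequence. Along it, both
gaps stay away from zero by Corollary~\ref{cor:gap}. By
Lemma~\ref{lem:moment}, (c) and (d) fail. Since $\sigma^2\le R^2/n$, so does
(b).
\end{proof}

\section{Block Error Probability}\label{sec:block}
The Maxwell construction makes the entropy per dimension small. To use
\eqref{eq:union} we need the total entropy $nH$ to be small. The following
lemma bridges the difference. Once $H$ is small, the zero-sum condition gives
each block a second look, which acts like a reduction of the noise.

\begin{lemma}[Noise Reduction]\label{lem:reduce}
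Let $\Lambda$ be isotropic, $\epsilon\in(0,1]$, and
$H_\Lambda((1+\epsilon)^2s)\le\delta$. If $r\ge\max\{1,11p\delta\}$, then
\[
H_{\Lambda\otimes A_{p-1}}(s)\le
H_\Lambda\Bigl(\frac s{1+\epsilon^2/(18r)}\Bigr)+\Bigl(\frac{11p\delta}r\Bigr)^r .
\]
\end{lemma}
Appendix~\ref{app:reduce} gives the proof.

\begin{proof}[Proof of Theorem~\ref{th:code}]
The claims on quantization and covering follow from Theorem~\ref{th:cover}(d)
and Lemma~\ref{lem:average}. For coding, fix $\theta\in(0,1)$ and
$\epsilon\in(0,1]$. Choose first $\Delta_0\ge1$ large and then
$c\in(0,\frac12]$ small, so that
\begin{equation}\label{eq:choice}
\frac{e^{-2\Delta_0}}{4\theta^2}+\frac12\log\theta+\frac32c\Delta_0<0 .
\end{equation}
Set $r=x^{1-c/2}$ and $k=\lceil r(\log x)^2\rceil$. All estimates below are
for large $x$.

Let $\Lambda_1$ be the product \eqref{eq:tensor} without the factors of the
$2k$ largest primes dividing $d$. Let $\Lambda_2$ be obtained by restoring $k$
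of them, and let $\Lambda_3=\Lambda_{m,d}$. These $2k$ primes exceed $x/2$, so
their total weight is $O(k\log x/x)=o(1)$. Hence
$t_{\Lambda_1}/t_{\Lambda_3}\to1$. Define
\[
t_j=\theta\,t_{\Lambda_1}(1+\epsilon)^{-2(j-1)},\qquad j=1,2,3.
\]
By \eqref{eq:scale}, these numbers are $O(x)$.

\emph{First stage.} Apply Theorem~\ref{th:maxwell} with
$\Lambda^+=\Lambda_1$. Take as $p_i$ the primes above $P=e^{-\Delta_0}x$ whose
factor $A_{p-1}$ occurs in $\Lambda_1$, and let $\Lambda_0$ be the product of
the other factors. Then $\Delta\to\Delta_0$. By the Area Theorem and
Lemma~\ref{lem:iso}(ii),
\[
H_{\Lambda_0}(t_1)-\frac\Delta2=D_{\Lambda_0}(t_1)+\frac12\log\theta
\le\frac{e^{-2\Delta}}{4\theta^2}+\frac12\log\theta .
\]
With $\eta=x^{-c}$, the term $b(\eta)\Delta/(2\log P)$ tends to
$\frac32c\Delta_0$. By \eqref{eq:choice}, we get
$H_{\Lambda_1}(t_1)\le x^{-c}$.

\emph{Very small noise.} Each $\Lambda_j$ is contained in
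$p_{\max}^{-1}\Z^{m'}$, where $m'$ is the product of its primes. Its dimension
is $\varphi(m')\ge m'/x$. Enlarging the sum in \eqref{eq:L} to the whole of
this cubic lattice and applying \eqref{eq:union} to $\Z$, we find
\begin{equation}\label{eq:small}
H_{\Lambda_j}(x^{-5})\le xH_\Z(x^{-3})\le3xe^{-x^3/8}.
\end{equation}

\emph{Second and third stages.} Suppose that $H_{\Lambda_j}(t_j)\le\delta$,
where $j\in\{1,2\}$ and $\delta\le x^{-c}$. By Lemma~\ref{lem:ideal}, this bound
persists as further factors $A_{p-1}$ are added. So Lemma~\ref{lem:reduce}
applies at each of the next $k$ steps, for every $s\le t_{j+1}$. By the choice
of $k$,
\[
t_{j+1}\bigl(1+\epsilon^2/(18r)\bigr)^{-k}\le x^{-5}.
\]
Combining the $k$ inequalities with \eqref{eq:small} gives
\[
H_{\Lambda_{j+1}}(t_{j+1})\le3xe^{-x^3/8}+k\Bigl(\frac{11x\delta}r\Bigr)^r .
\]
For $j=1$ and $\delta=x^{-c}$, the right side is at most $e^{-r}$. For $j=2$
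and $\delta=e^{-r}$, it is at most $e^{-r^2/2}$.

Since $r^2\ge x^{3/2}$ and $n\le4^x$, \eqref{eq:union} shows that
$P_e(\Lambda_3,t)\le\exp(-x^{3/2}/3)$ for all $t\le t_3$. Finally,
$t_3/t_{\Lambda_3}\to\theta(1+\epsilon)^{-4}$, which can be taken as close to
$1$ as we wish.
\end{proof}

\section{Some Further Examples}
\begin{example}[Euclidean Minima]
The Euclidean minimum of a number field $K$ is
$M(K)=\sup_{y\in K}\inf_{\alpha\in\mathcal O_K}|N(y-\alpha)|$.
Bayer-Fluckiger \cite{Bay06} proved $M(K)\le2^{-n}\sqrt{|d_K|}$ for cyclotomic
fields, where $d_K$ is the discriminant. Under the form
$\operatorname{Tr}(\alpha\bar\beta)$ the ring has covolume $\sqrt{|d_K|}$, and
the arithmetic-geometric mean inequality gives $M(K)\le(R^2/n)^{n/2}$. If
$\kappa(m)\to\infty$, Theorem~\ref{th:cover} therefore yields
\[
M(\mathbb Q(\zeta_m))\le\bigl(\sqrt{2\pi e}-o(1)\bigr)^{-n}\sqrt{|d_K|}.
\]
Here $\sqrt{2\pi e}\approx4.13$. Since $R^2\ge nt_\Lambda$ for every lattice,
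this is the best constant that the covering radius bound can give.
\end{example}

\begin{example}[The Ring Is Not Good for Coding]\label{ex:ring}
Let $m$ be as in Theorem~\ref{th:code}, let $\Lambda=\Z[\zeta_m]$, and let
$t=\theta t_\Lambda$ with $\theta>0$ fixed. The $m$ roots of unity $v$ have
squared length $\lambda^2=\varphi(m)/m$. They are shortest vectors, so their
mutual distances are at least $\lambda$. By Sudakov's inequality and Gaussian
concentration, $\max_v\langle Z_t,v\rangle$ is at least a constant times
$\lambda\sqrt{t\log m}$ with probability tending to one. Mertens' theorem gives
$\lambda^2/t=O(x/\log x)=o(\log m)$. The maximum thus exceeds $\lambda^2/2$,
and $P_e(\Lambda,t)\to1$. A vanishing gap alone is therefore not enough for
coding.
\end{example}

\section{Conclusion}
Tensoring with root lattices of large rank, or with their duals, acts on the
EXIT curve of an isotropic lattice by a Maxwell construction. This determines
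which cyclotomic rings are good for covering and quantization, and it gives
explicit ideals that achieve capacity. Several questions remain.

First, Theorem~\ref{th:code} concerns the nearest-point decoder, and we give no
efficient algorithm. Polynomial-time nearest-point algorithms are known when
the conductor has at most two prime factors \cite{DvW18}, but our lattices need
many.

Second, the convergence we prove is slow, because $\kappa(m)$ is at most of
order $\log\log m$. The covering density $e^{o(n)}$ that we obtain is far from
the polynomial density of \cite{Rog59}. We make no claim about sphere packing.

Finally, the argument uses the tensor decomposition \eqref{eq:tensor}. We do
not know whether \emph{every} nonzero ideal of $\Z[\zeta_m]$ is good for
quantization when $\kappa(m)\to\infty$.

\appendices
\section{Proof of Lemma~\ref{lem:moment}}\label{app:moment}
Let $\omega(t)^2=\E\dist(Z_t,\Lambda)^2/n$. Then $\omega(t)\le\sqrt t$ and
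$\omega(\infty)=\sigma$. The squared distance to $\Lambda$ is Lipschitz on the
torus, and its gradient has length $2\dist(\cdot,\Lambda)$ almost everywhere.
The heat equation, integration by parts, and Cauchy--Schwarz give
\[
\Bigl|\frac{\de}{\de t}\,n\omega^2\Bigr|
\le\E\bigl[\dist(Z_t,\Lambda)\,|f_t(Z_t)|/t\bigr]\le n\omega\sqrt{q(t)/t}.
\]
Integrating from $t_\Lambda$ to infinity, we get
\[
\xi\le\frac\sigma{\sqrt{t_\Lambda}}-1\le
\frac12\int_1^\infty\sqrt{\frac{q(yt_\Lambda)}y}\,\de y .
\]
Write $\gamma=\gamma(\Lambda)$, which is at most $\frac14$ by
Lemma~\ref{lem:iso}(ii). Split the integral at $y_0=\gamma^{-1/2}$. By
Cauchy--Schwarz and the Area Theorem, the first part is at most
$\sqrt{2\gamma y_0}$. By Lemma~\ref{lem:iso}(ii), the second is at most
$2y_0^{-1/2}$. Hence $\xi\le2\gamma^{1/4}$.

For the other inequality, let $U$ be uniform on the Voronoi cell and take
$t=\sigma^2$. Then $\mathrm{KL}(U\|Z_t)=n\xi$. Let $\phi_t$ be the density of
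$Z_t$, so that $L_t=\log(\mu_t/\phi_t)$. Jensen's inequality gives
$\E\log\mu_t(U)\le-\log V$, and therefore
\[
\E L_t(U)\le-\log V-\E\log\phi_t(U)=n\xi .
\]
Talagrand's transportation inequality \cite{Tal96} provides a coupling with
$\E|U-Z_t|^2\le2t\,\mathrm{KL}(U\|Z_t)$. We also have
$\E|\nabla L_t(Z_t)|^2\le n/t$. By convexity of $L_t$,
\[
nH(t)\le\E L_t(U)+\E\langle\nabla L_t(Z_t),Z_t-U\rangle\le n\xi+n\sqrt{2\xi}.
\]
Finally, $\gamma\le H(t)$ because $t\ge t_\Lambda$.\hfill$\square$

\section{Proof of Lemma~\ref{lem:reduce}}\label{app:reduce}
We estimate all blocks but one with a Lipschitz estimator. The sum of the
errors is then the noise in a second look at the remaining block, and we
compare this noise with a Gaussian.

\subsection{A Lipschitz Estimator}
Put $T=(1+\epsilon)^2s$, $\lambda=\epsilon/2$, and
$K=(1+\lambda)/\lambda\le3/\epsilon$. The function $F=TL_T$ is smooth, convex,
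and nonnegative. It satisfies $\nabla F(z+v)=\nabla F(z)+v$ for $v\in\Lambda$.
Using its Moreau envelope, define
\[
F_\lambda(y)=\min_z\Bigl\{F(z)+\frac{|z-y|^2}{2\lambda}\Bigr\},\qquad
\psi(z)=\nabla F_\lambda((1+\lambda)z).
\]
The envelope is smooth, with $0\le F_\lambda\le F$ and
$0\preceq\nabla^2F_\lambda\preceq I/\lambda$. Its gradient at
$z+\lambda\nabla F(z)$ equals $\nabla F(z)$. Consequently $z-\psi(z)$ is
$\Lambda$-periodic, and $\nabla\psi$ is symmetric with
$0\preceq\nabla\psi\preceq KI$. Moreover, $\psi$ commutes with the
automorphisms of $\Lambda$. In particular, it is odd.

Convexity gives
\[
\lambda\langle\psi(z),z\rangle\le
F_\lambda((1+2\lambda)z)-F_\lambda((1+\lambda)z)\le F((1+\epsilon)z).
\]
For $Z$ Gaussian of variance $s$, it follows from \eqref{eq:L} that
$\lambda\E\langle\psi(Z),Z\rangle\le Tn\delta$. By Gaussian integration by
parts and isotropy,
\begin{equation}\label{eq:mean}
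\E\nabla\psi(Z)\preceq\frac{T\delta}{\lambda s}I\preceq4K\delta I.
\end{equation}

Use the notation of Section~\ref{sec:step} with variance $s$, and let
$N=\sum_{i=2}^p\psi(Z_i)$. Since $Z_i-\psi(Z_i)$ is a function of $Y_i$, the
vector $Z_1+N$ is a function of $(Y,S)$. Given $S$, any $p-1$ blocks determine
the last. Subadditivity of entropy and symmetry in \eqref{eq:chain} now give
\begin{equation}\label{eq:oneblock}
nH_{\Lambda\otimes A_{p-1}}(s)\le H(Z_1\mid Y_1,Z_1+N).
\end{equation}

\subsection{Splitting the Noise}
We use a martingale embedding, as in \cite{EMZ20}. For $i\ge2$, write
$Z_i=B_i(s)$ with independent Brownian motions $B_i$. By It\^o's formula,
\[
N=\sum_{i=2}^p\int_0^s\Gamma_i(u)\,\de B_i(u),\qquad
\Gamma_i(u)=\E[\nabla\psi(Z_i)\mid B_i(u)].
\]
For fixed $u$, the matrices $M_i=\Gamma_i(u)^2/K^2$ are independent and satisfy
$0\preceq M_i\preceq I$. By \eqref{eq:mean}, $\E M_i\preceq4\delta I$. Let
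$M=\sum_iM_i$, and let $\Pi=\Pi(u)$ project onto the eigenspaces of $M$ with
eigenvalue above $r$.

Define $\nu$ by $e^\nu=r/(4p\delta)$. Then $\nu\ge1$, and
$\E e^{\nu M_i}\preceq I+e^\nu\E M_i\preceq e^{r/p}I$.
Following \cite{AW02}, apply the Golden--Thompson inequality
$\tr e^{A+B}\le\tr(e^Ae^B)$ to one summand at a time. This gives
$\E\tr e^{\nu M}\le ne^r$. Since $y\le re^{\nu(y-r)}$ for $y\ge r$,
\begin{equation}\label{eq:chernoff}
\E\tr(\Pi M)\le rne^{r-\nu r}\le rn\Bigl(\frac{11p\delta}r\Bigr)^r .
\end{equation}

Set
\[
N''=\sum_{i=2}^p\int_0^s\Pi\,\Gamma_i\,\de B_i,\qquad N'=N-N'',\qquad \tau=K^2rs.
\]
By the It\^o isometry and \eqref{eq:chernoff},
\begin{equation}\label{eq:rest}
\E|N''|^2\le\tau n(11p\delta/r)^r.
\end{equation}
The martingale defining $N'$ has covariance rate
$Q=K^2(I-\Pi)M\preceq K^2rI$. Let $B$ be a further independent Brownian motion.
By L\'evy's characterization, $N'+\int_0^s(K^2rI-Q)^{1/2}\,\de B$ is Gaussian
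of variance $\tau$. The added term has mean zero given the $B_i$. By Jensen's
inequality, the expectation of any convex function of $N'$ is therefore at
most its expectation under that Gaussian.

\subsection{Finishing the Proof}
Let $W$ be an independent Gaussian of variance $\tau$. Reveal $N''+W$ to the
decoder in \eqref{eq:oneblock}. This lowers the conditional entropy by at most
$I(N'';N''+W)\le\E|N''|^2/(2\tau)$. The decoder can then form $O=Z_1+N'-W$.
By \eqref{eq:rest},
\[
nH_{\Lambda\otimes A_{p-1}}(s)\le H(Z_1\mid Y_1,O)+n(11p\delta/r)^r .
\]
A conditional entropy is at most the cross-entropy with respect to any
conditional law. Use the law on the coset $Y_1$ with weights proportional to
$\exp(-|z|^2/(2s)-|O-z|^2/(4\tau))$. With $1/s'=1/s+1/(2\tau)$, this gives
\[
H(Z_1\mid Y_1,O)\le\E L_{s'}\Bigl(\frac{s'}sZ_1-\frac{s'}{2\tau}(N'-W)\Bigr).
\]
The function $L_{s'}$ is convex, and $Z_1$, $N'$, $W$ are independent. The
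right side can thus only increase when $N'$ is replaced by a Gaussian of
variance $\tau$. The argument of $L_{s'}$ is then Gaussian of variance $s'$, so
the bound becomes $nH_\Lambda(s')$. Since
\[
s'=\frac s{1+1/(2K^2r)}\le\frac s{1+\epsilon^2/(18r)},
\]
the lemma follows.\hfill$\square$

\end{document}
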